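\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[authoryear]{natbib}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage{hyperref}

\DeclareMathOperator{\COR}{COR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\xcp}{\operatorname{xc}_{SDP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SDP}{\mathbb{S}_+}
\newcommand{\T}{\intercal}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Approximation Limits of Semidefinite Programs for CLIQUE}
\author{Claude}
\date{Autonomous unpublished manuscript}

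\begin{document}
\maketitle

\begin{abstract}
Braun, Fiorini, Pokutta and Steurer proved that linear programs approximating
CLIQUE within a factor $n^{1/2-\epsilon}$ have size $2^{\Omega(n^{2\epsilon})}$.
Braverman and Moitra then obtained the optimal bound $2^{\Omega(n/\rho)}$ for
factor $\rho$. We treat arbitrary \emph{semidefinite} programs, for the same
encoding of CLIQUE. We prove that the smallest semidefinite program achieving
factor $n^{1-\epsilon}$ has size $2^{n^{\epsilon-o(1)}}$. More precisely, for every
$\rho$, semidefinite programs reduce the exponent $n/\rho$ by a factor of at most
$2^{O(\sqrt{\log\rho\log\log\rho})}$. We also show that they do reduce it by a
factor of $2^{\Omega(\sqrt{\log\rho})}$, up to an additive $O(\log^2\rho)$. So the
bound $2^{\Omega(n/\rho)}$ is false for semidefinite programs, and the true saving
is $2^{(\log\rho)^{1/2+o(1)}}$.

The lower bound rests on a smoothing lemma for functions with positive
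semidefinite values. Its cost in the number of vertices is only logarithmic
in~$\rho$.
\end{abstract}

\section{Introduction}

A lower bound on the size of approximate extended formulations (EFs) applies to
all relaxations of a problem at once, however they were designed, and needs no
complexity assumption. \citet{BFPS} introduced a framework for such bounds and
applied it to the maximum clique problem (CLIQUE). In their encoding the feasible
region depends only on the number $n$ of vertices, and the graph determines the
objective function. Their main theorem says that a linear program (LP) with
approximation factor $n^{1/2-\epsilon}$ has size $2^{\Omega(n^{2\epsilon})}$.

That theorem and its later improvements come from shifts of the unique
disjointness matrix. This route is closed for semidefinite programs (SDPs), since
\citet{BFPS} also show that the underlying pair of polyhedra has a semidefinite EF
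of size $n+1$. They leave approximation limits for SDPs open. In this paper we
determine the trade-off between size and approximation factor for SDP relaxations
of CLIQUE, over the whole range of factors, up to lower-order terms that we also
nearly determine.

\subsection{Related Work}

For LPs the trade-off is known. \citet{BM} proved that factor $\rho$ requires
size $2^{\Omega(n/\rho)}$; see also \citet{BP}. Conversely, splitting the vertices
into $\lfloor\rho\rfloor$ blocks and describing each block exactly gives an LP of
size $2^{O(n/\rho)}n^{O(1)}$.

For particular SDPs, \citet{Feige} showed that the Lov\'asz theta function has
gap $n/2^{O(\sqrt{\log n})}$. \citet{Tulsiani}, building on \citet{Schoenebeck},
obtained the gap $n/2^{O(\sqrt{\log n\log\log n})}$ for
$2^{\Omega(\sqrt{\log n\log\log n})}$ levels of the Lasserre hierarchy. As in
Tulsiani's work, our hard graphs are consistency graphs \citep{FGLSS} of random
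linear constraints. We choose their parameters according to the trade-off between
density and local uniformity studied by \citet{KMOW}.

The first superpolynomial bounds for general SDP formulations of explicit problems
are due to \citet{LRS}. Using them, \citet{Bazzi} excluded constant-factor
approximations of independent set by SDPs of polynomial size, even if the SDP may
depend on the graph. Exponential bounds are very recent. \citet{OpenAI} obtains one
for the perfect matching polytope, and \citet{KL} prove
$2^{\Omega(n/\log^2 n)}$ for constant-factor approximations of constraint
satisfaction problems. The preprint \citet{BI} derives exponential bounds for exact
and approximate formulations from bounded independence. Bounded independence is also
the hypothesis of our Theorem~\ref{thm:rank}. We have not had access to the full
text of that preprint, and we claim no priority for this general principle.

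We follow \citet{LRS} and \citet{KL} in replacing one side of a positive
semidefinite (PSD) factorization by a square of low degree. In particular,
Lemma~\ref{lem:smooth} plays the role of \citet[Lemma~3.3]{KL}, with a different
proof. The lifting theorems of these two papers pay for the supremum norm of a
pseudodensity. With the standard estimate of that norm, applying them to CLIQUE
multiplies the number of vertices by at least a power of $\rho$. To reach the
factor $n^{1-\epsilon}$ we can afford only $\rho^{o(1)}$.

Our upper bound uses the positivity of odd moments, an idea of \citet{KM}.
\citet{Lovett} applied this idea to independent sets, by conditioning a
pseudodistribution and taking entrywise powers of its normalized covariance matrix.
Lemma~\ref{lem:large} is a version of that argument which runs for any number of
levels and allows non-edges to be penalized rather than forbidden.

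\subsection{Contribution}

Let $\xcp(n,\rho)$ be the minimum size of a $\rho$-approximate semidefinite EF of
CLIQUE on $n$ vertices. Logarithms are to base~$2$. We prove that, for an absolute
constant $C$ and all $4\le\rho\le n$,
\begin{equation}\label{eq:main}
\left\lfloor \frac n\rho\,2^{-C\sqrt{\log\rho\log\log\rho}}\right\rfloor
\;\le\;\log\xcp(n,\rho)\;\le\;
C\left(\frac n\rho\,2^{-\frac19\sqrt{\log\rho}}+\log^2\rho\right).
\end{equation}
There are three parts to this.
\begin{enumerate}
\item We prove a smoothing lemma for PSD-valued functions on products of large
alphabets, and deduce a lower bound on PSD rank. The lemma takes several copies of
each coordinate and selects one of them. Logarithmically many copies suffice.

\item We prove the lower bound in \eqref{eq:main} (Theorem~\ref{thm:lower}). It
extends the main theorem of \citet{BFPS} from LPs to SDPs and from
$n^{1/2-\epsilon}$ to $n^{1-\epsilon}$, with the optimal size
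$2^{n^{\epsilon-o(1)}}$. It also shows that every SDP of polynomial or
quasi-polynomial size has the gap that \citet{Tulsiani} proved for the Lasserre
hierarchy.

\item We prove the upper bound in \eqref{eq:main} (Theorem~\ref{thm:upper}). Thus
the bound of \citet{BM} does not hold verbatim for SDPs, even if one allows a
polylogarithmic loss in the exponent.
\end{enumerate}

\subsection{Outline}

Section~\ref{sec:framework} describes the model and reduces the problem to PSD
rank. Section~\ref{sec:smooth} contains the smoothing lemma and the PSD rank bound.
We apply them to CLIQUE in Section~\ref{sec:lower}, and construct the nearly
matching SDP in Section~\ref{sec:upper}.

\section{Framework for Approximation Limits of SDPs}\label{sec:framework}

\subsection{Preliminaries}

We write $\SDP^r$ for the cone of real PSD matrices of order $r$,
$\inp{\cdot}{\cdot}$ for the Frobenius inner product and $\|\cdot\|_F$ for its norm.
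The \emph{PSD rank} of a nonnegative matrix $M$ is the least $r$ for which
$M_{uz}=\inp{A_u}{B_z}$ with $A_u,B_z\in\SDP^r$.

Let $\Sigma=\F_2^k$. The characters of $\Sigma^m$ are
$\chi_\gamma(y)=(-1)^{\sum_j\gamma_j^\T y_j}$ for $\gamma\in\Sigma^m$. Let $|\gamma|$
be the number of $j\in[m]$ with $\gamma_j\ne0$. A scalar or matrix-valued function
$f=\sum_\gamma\hat f(\gamma)\chi_\gamma$ has \emph{degree} at most $d$ if it equals
$f^{\le d}\coloneqq\sum_{|\gamma|\le d}\hat f(\gamma)\chi_\gamma$. Expectations are
uniform unless stated otherwise, and $\|f\|_q\coloneqq(\E\|f(y)\|_F^q)^{1/q}$.

We use two published inequalities. The first is due to \citet{Bourgain}; see also
\citet[Section~10.4]{ODonnell}. There is an absolute integer $\kappa\ge1$,
independent of $\Sigma$ and $m$, such that
\begin{equation}\label{eq:bourgain}
\|f^{\le d}\|_6\le\kappa^d\|f\|_6
\end{equation}
for all real functions $f$ and all $d$. The same holds for matrix-valued $f$: apply
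\eqref{eq:bourgain} to the inner product of $f$ with a standard Gaussian matrix, and
average the sixth powers.

For the second, fix $1<p\le2$ and put $H(Q)\coloneqq\E\tr Q^p-\tr(\E Q)^p$ for a
random PSD matrix $Q$ taking finitely many values. \citet[Theorem~2.5]{CT} prove
that $H$ is subadditive. In particular, if $Q$ is a function of independent
variables $u_1,u_2$, then $H(Q)\le\E H(Q\mid u_1)+\E H(Q\mid u_2)$. Since
$\E H(Q\mid u_i)=H(Q)-H(\E[Q\mid u_i])$, this is the case $\ell=2$ of
\begin{equation}\label{eq:CT}
\sum_{s=1}^{\ell}H(\E[Q\mid u_s])\le H(Q)
\qquad\text{for $Q$ a function of independent $u_1,\dots,u_\ell$.}
\end{equation}
The general case follows by grouping $u_2,\dots,u_\ell$ into one variable and using
induction.

We also use the operator monotonicity of $x\mapsto x^{p-1}$, and \emph{Klein's
principle}: if $\sum_i f_i(x)g_i(y)\ge0$ for all $x,y\ge0$, then
$\sum_i\tr f_i(X)g_i(Y)\ge0$ for all PSD matrices $X,Y$. The latter is seen by
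expanding $X$ and $Y$ in their eigenbases.

\subsection{The Encoding of CLIQUE and Approximate Semidefinite EFs}

We use the encoding of \citet{BFPS} without change. The feasible solutions are the
matrices $bb^\T$ with $b\in\{0,1\}^n$, and their convex hull is the correlation
polytope $\COR(n)$. For a graph $G$ with $V(G)\subseteq[n]$, let $\bar E(G)$ be the
set of \emph{ordered} pairs of distinct nonadjacent vertices of $G$. The objective
function of $G$ is
\[
\inp{w^G}{x}\coloneqq\sum_{i\in V(G)}x_{ii}-\sum_{(i,j)\in\bar E(G)}x_{ij}.
\]
Its maximum over $\COR(n)$ is the clique number $\omega(G)$.

A \emph{semidefinite EF of size} $r\ge1$ of a set $K\subseteq\R^{n\times n}$ is a
system
\begin{equation}\label{eq:EF}
\inp{E_i}{x}+\inp{F_i}{Y}=g_i\quad(i\in I),\qquad Y\in\SDP^r,
\end{equation}
with $I$ finite, whose projection to the $x$-variables is $K$. It is a
\emph{$\rho$-approximate semidefinite EF of CLIQUE} if $\COR(n)\subseteq K$ and
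$\inp{w^G}{x}\le\rho\,\omega(G)$ for all $x\in K$ and all $G$ as above. LPs are the
special case in which $Y$ is constrained to be diagonal.

\subsection{Factorization and Rescaling}

Part~(i) of the next lemma is one direction of the factorization theorem of
\citet{GPT}. Part~(ii) is a form of the rescaling of \citet{BDP}. We include the
short proofs.

\begin{lem}\label{lem:factor}
\leavevmode
\begin{enumerate}
\item Let $K$ have a semidefinite EF of size $r$. Take finitely many points
$x_z\in K$ and finitely many inequalities $\inp{w_u}{x}\le c_u$ valid for $K$. Then
the slack matrix $(c_u-\inp{w_u}{x_z})_{u,z}$ has PSD rank at most $r+1$.
\item A matrix with entries in $[0,1]$ and PSD rank $r$ has a factorization
$\inp{A_u}{B_z}$ of order $r$ with $\tr A_u\le1$ and $\tr B_z\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) In \eqref{eq:EF}, the range of a feasible $Y$ of maximum rank contains the range
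of every feasible $Y$. After restricting to this subspace, the system is strictly
feasible. By SDP duality there are multipliers $\mu_i$, depending on $u$, with
$\sum\mu_iE_i=w_u$, $\sum\mu_iF_i\succeq0$ and $\sum\mu_ig_i\le c_u$. If $(x_z,Y_z)$
is feasible, then
\[
c_u-\inp{w_u}{x_z}=\Big\langle\sum\mu_iF_i,\,Y_z\Big\rangle+\Big(c_u-\sum\mu_ig_i\Big).
\]
The last term needs one more diagonal entry.

(ii) By minimality of $r$, the ranges of the $B_z$ span $\R^r$. Choose $\bar B$ of
maximum determinant in the convex hull of the $B_z$, and change basis so that
$\bar B=I$. Optimality gives $\tr(B_z-I)\le0$. Moreover
$\tr A_u=\inp{A_u}{\bar B}$ is an average of entries of the matrix.
\end{proof}

\section{A Smoothing Lemma and Lower Bounds on PSD Rank}\label{sec:smooth}

In this section $m,d,\ell$ are positive integers. For an array
$u\in\Sigma^{m\times\ell}$ and a \emph{selector} $s\in[\ell]^m$, let
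$u_s\coloneqq(u_{1s_1},\dots,u_{ms_m})\in\Sigma^m$. For a function $A$ on
$\Sigma^{m\times\ell}$, let
\[
A_s(y)\coloneqq\E[A(u)\mid u_s=y]\qquad(y\in\Sigma^m).
\]
We fix the absolute constant $\lambda\coloneqq2(10\kappa^2)^4$ and assume that, for
some $q\ge2$,
\begin{equation}\label{eq:params}
2^q\ge 2em|\Sigma|/d\qquad\text{and}\qquad\ell\ge\lambda^2q.
\end{equation}

\subsection{The Smoothing Lemma}

\begin{lem}\label{lem:smooth}
Assume \eqref{eq:params}. Let $A\colon\Sigma^{m\times\ell}\to\SDP^r$ satisfy
$\tr A(u)\le1$ for all $u$. Then there are functions
$\tilde A_s\colon\Sigma^m\to\SDP^r$ of degree at most $2d$ such that
\[
\E_s\|A_s-\tilde A_s\|_2\le r\,2^{-d}.
\]
\end{lem}

The point is that $\tilde A_s$ is PSD \emph{everywhere}, which truncating the Fourier
expansion of $A_s$ would not ensure.

\begin{proof}
Let $p\coloneqq q/(q-1)\in(1,2]$. For $y\in\Sigma$, let $v(y)\in\R^\Sigma$ be the
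column vector with entries $\lambda^{-|\gamma|/2}\chi_\gamma(y)$, where
$\gamma\in\Sigma$ and so $|\gamma|\in\{0,1\}$. For $y\in\Sigma^m$, let
$V(y)\coloneqq v(y_1)\otimes\dots\otimes v(y_m)\otimes I_r$. In the first two steps
we show that for every $m$, every $r$ and every $A$ with values in $\SDP^r$, there
are PSD matrices $\Gamma_s$ of order $|\Sigma|^mr$ with
\begin{equation}\label{eq:gram}
A_s(y)=V(y)^\T\Gamma_sV(y)\quad\text{for all $s,y$,}\qquad
\E_s\tr\Gamma_s^p\le\E_u\tr A(u)^p.
\end{equation}
These two steps use only $\ell\ge\lambda^2q$, and no bound on the trace.
\medskip

\noindent\textsl{Step 1: One coordinate.}
Let $m=1$ and $\bar A\coloneqq\E A$. Fix $s\in[\ell]$ and put
$a(y)\coloneqq A_s(y)^{1/2}$. Let $L$ be the block column with blocks
$\lambda^{|\gamma|/2}\hat a(\gamma)$ for $\gamma\in\Sigma$, and let
$\Gamma_s\coloneqq LL^\T$. Then $V(y)^\T L=a(y)$, which gives the identity in
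\eqref{eq:gram}.

The matrix $\Gamma_s$ has the same nonzero eigenvalues as
\[
L^\T L=\bar A+(\lambda-1)W,\qquad\text{where}\quad
W\coloneqq\sum_{\gamma\ne0}\hat a(\gamma)^2=\E(a-\E a)^2.
\]
We have $W\preceq\E a^2=\bar A$, so $L^\T L\preceq\lambda\bar A$. We also have
$W\preceq\E(a-\bar A^{1/2})^2$. By convexity of $X\mapsto\tr X^p$ and then operator
monotonicity,
\begin{equation}\label{eq:loss}
\tr\Gamma_s^p-\tr\bar A^p
\le p(\lambda-1)\tr\big((L^\T L)^{p-1}W\big)
\le p\lambda^2\E\tr\big(\bar A^{p-1}(A_s^{1/2}-\bar A^{1/2})^2\big).
\end{equation}

For $x>0$ we have $x^p\ge x+(p-1)x\ln x$ and $x\ln x\ge2x-2\sqrt x$. Therefore
$x^p-1-p(x-1)\ge(p-1)(\sqrt x-1)^2$. By homogeneity and continuity,
\[
(p-1)\,y^{p-1}(\sqrt x-\sqrt y)^2\le x^p-y^p-py^{p-1}(x-y)\qquad(x,y\ge0).
\]
Apply Klein's principle to the matrices $A_s(y)$ and $\bar A$, and average over
$y\in\Sigma$. The last term drops out because $\E A_s=\bar A$. Thus the right-hand
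side of \eqref{eq:loss} is at most
$\frac{p}{p-1}\lambda^2H(A_s)=q\lambda^2H(A_s)$. Averaging over $s$ and using
\eqref{eq:CT}, we get
\[
\E_s\tr\Gamma_s^p\le\tr\bar A^p+\frac{q\lambda^2}{\ell}H(A)
\le\tr\bar A^p+H(A)=\E\tr A^p.
\]

\noindent\textsl{Step 2: Induction on the number of coordinates.}
Let $m>1$. Write $u=(u',u_m)$ with $u_m\in\Sigma^\ell$, and similarly $s=(s',s_m)$
and $y=(y',y_m)$. For each $u'$, Step~1 applied to $A(u',\cdot)$ gives PSD matrices
$A^{(s_m)}(u')$ of order $|\Sigma|r$. Averaging its two conclusions over $u'$, we
obtain
\[
A_s(y)=(v(y_m)\otimes I_r)^\T A^{(s_m)}_{s'}(y')\,(v(y_m)\otimes I_r),\qquad
\E_{s_m}\E_{u'}\tr A^{(s_m)}(u')^p\le\E\tr A^p.
\]
Now \eqref{eq:gram} follows from the induction hypothesis for each of the functions
$A^{(s_m)}$.
\medskip

\noindent\textsl{Step 3: The Fourier tail of a square root.}
From now on $\tr A\le1$, so $\E_s\tr\Gamma_s^p\le1$. Put
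$a_s(y)\coloneqq V(y)^\T\Gamma_s^{1/2}$ and $e_s\coloneqq a_s-a_s^{\le d}$. Then
$a_sa_s^\T=A_s$, and hence $\|a_s(y)\|_F\le1$ for all $y$. By Parseval's identity,
$\|e_s\|_2^2=\tr(D\Gamma_s)$, where $D$ is block diagonal, with block
$\lambda^{-|\gamma|}I_r$ if $|\gamma|>d$ and block $0$ otherwise. By
\eqref{eq:params}, $\binom mi|\Sigma|^i\le2^{(q-1)i}$ for $i>d$. So
\[
\tr D^q\le r\sum_{i>d}2^{-i}(2/\lambda)^{qi}\le r\,(2/\lambda)^{qd}.
\]
H\"older's inequality for Schatten norms gives
\begin{equation}\label{eq:tail}
\E_s\|e_s\|_2^2\le(\tr D^q)^{1/q}\,\E_s(\tr\Gamma_s^p)^{1/p}\le r\,(2/\lambda)^d.
\end{equation}

\noindent\textsl{Step 4: Squaring the truncation.}
Let $\tilde A_s\coloneqq a_s^{\le d}(a_s^{\le d})^\T$. It has PSD values and degree
at most $2d$. Since $A_s-\tilde A_s=a_se_s^\T+e_sa_s^\T-e_se_s^\T$, we have
\[
\|A_s-\tilde A_s\|_2\le2\|e_s\|_2+\|e_s\|_4^2
\le2\|e_s\|_2+\|e_s\|_2^{1/2}\|e_s\|_6^{3/2}.
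\]
Here $\|e_s\|_2\le1$, and $\|e_s\|_6\le2\kappa^d$ by \eqref{eq:bourgain}. So the
right-hand side is at most $5\kappa^{2d}\|e_s\|_2^{1/2}$. By \eqref{eq:tail} and
Jensen's inequality, its average over $s$ is at most
\[
5\kappa^{2d}r^{1/4}(2/\lambda)^{d/4}=5r^{1/4}10^{-d}\le r\,2^{-d}.\qedhere
\]
\end{proof}

\subsection{Lower Bounds from Bounded Independence}

A random $\mathbf y\in\Sigma^m$ is \emph{$t$-wise uniform} if
$\E\chi_\gamma(\mathbf y)=0$ whenever $0<|\gamma|\le t$.

\begin{thm}\label{thm:rank}
Assume \eqref{eq:params}. Let $\mathcal Z$ be a finite set, and let
$F(y,z)=\sum_{i=1}^Rf_i(y)g_i(z)$ be a function on $\Sigma^m\times\mathcal Z$, where
$|f_i|,|g_i|\le1$ and each $f_i$ has degree at most $2d$. Suppose that:
\begin{enumerate}
\item there is a random pair $(\mathbf y,\mathbf z)$ such that $\mathbf y$ is
$4d$-wise uniform and $\E F(\mathbf y,\mathbf z)\le-1$;
\item the set $\mathcal U\subseteq\Sigma^{m\times\ell}$ misses at most a fraction
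$1/(4R^2)$ of all arrays, and the matrix
\[
M_{u,(s,z)}\coloneqq F(u_s,z)\qquad(u\in\mathcal U,\ s\in[\ell]^m,\ z\in\mathcal Z)
\]
is nonnegative.
\end{enumerate}
Then the PSD rank $r$ of $M$ satisfies $r^2\ge2^d/(2R)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:factor}(ii), $M_{u,(s,z)}=R\inp{A(u)}{B_{s,z}}$ with PSD matrices
satisfying $\tr A(u)\le1$ and $\|B_{s,z}\|_F\le\tr B_{s,z}\le r$. Set
$A(u)\coloneqq0$ for $u\notin\mathcal U$. Let $\beta_s(y)$ be the probability that
$u\notin\mathcal U$ given $u_s=y$. Then $\|\beta_s\|_2^2\le\E\beta_s\le1/(4R^2)$,
and for all $s,y,z$,
\[
R\inp{A_s(y)}{B_{s,z}}=(1-\beta_s(y))F(y,z).
\]
Project both sides, as functions of $y$, to degree at most $2d$. With $\tilde A_s$
from Lemma~\ref{lem:smooth}, this gives
\begin{equation}\label{eq:split}
F(y,z)=R\inp{\tilde A_s(y)}{B_{s,z}}
+R\inp{(A_s-\tilde A_s)^{\le2d}(y)}{B_{s,z}}
+\sum_{i=1}^R(f_i\beta_s)^{\le2d}(y)\,g_i(z).
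\end{equation}
The first term on the right is nonnegative everywhere. For any scalar or
matrix-valued $f$, the function $\|f^{\le2d}(y)\|_F^2$ has degree at most $4d$. So it
has the same mean at $\mathbf y$ as at a uniform point, and therefore
$\E\|f^{\le2d}(\mathbf y)\|_F\le\|f\|_2$. Taking the expectation of
\eqref{eq:split} at $(\mathbf y,\mathbf z)$, we find
\[
-1\ge-Rr\|A_s-\tilde A_s\|_2-R\|\beta_s\|_2\ge-Rr\|A_s-\tilde A_s\|_2-\tfrac12.
\]
Averaging over $s$ yields $Rr^22^{-d}\ge\frac12$.
\end{proof}

\section{Semidefinite Inapproximability of CLIQUE}\label{sec:lower}

We first build a family of graphs indexed by arrays, almost all of which have small
clique number. We then apply Theorem~\ref{thm:rank} to its slack matrix.

\subsection{A Hard Family of Graphs}\label{sec:family}

For integers $k\ge4$ and $d\ge1$, let $\Sigma\coloneqq\F_2^k$ and
\[
h\coloneqq\big\lceil\sqrt{k/\log k}\,\big\rceil+1,\quad
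\Lambda\coloneqq\big\lceil2^{3k/(h-1)}\big\rceil,\quad
\ell\coloneqq6\lambda^2k,\quad
N\coloneqq4dk\Lambda,\quad
m\coloneqq2^kN.
\]
Then $h\ge3$, $\Lambda\le4^k$ and $N\le8^kd$. Moreover
$2em|\Sigma|/d=8ek\Lambda4^k\le2^{6k}$, so \eqref{eq:params} holds with $q=6k$.

Fix a linear code $\mathcal C\subseteq\Sigma$, depending only on $k$, such that
$|\mathcal C|\le2k^{2h}$ and every nonzero word of $\mathcal C^\perp$ has Hamming
weight at least $2h$. Such a code exists. Indeed, fewer than $k^{2h}$ nonzero words
have weight below $2h$, and each is orthogonal to $\lceil2h\log k\rceil$ random
generators with probability at most $k^{-2h}$.

We consider assignments $\xi\in\F_2^{k\times N}$ to $kN$ variables. Given
$\pi_1,\dots,\pi_m\in[N]^k$, write
\[
\xi|_j\coloneqq(\xi_{1,\pi_j(1)},\dots,\xi_{k,\pi_j(k)})\in\Sigma.
\]

\begin{lem}\label{lem:uniform}
One can choose $\pi_1,\dots,\pi_m$ so that the following holds. If $\xi$ and
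$\mathbf z\in\mathcal C^m$ are uniform and independent, then the vector $\mathbf y$
with $\mathbf y_j\coloneqq\xi|_j+\mathbf z_j$ is $4d$-wise uniform.
\end{lem}

\begin{proof}
For nonempty $J\subseteq[m]$, call $(j,i)\in J\times[k]$ \emph{shared} if
$\pi_j(i)=\pi_{j'}(i)$ for some other $j'\in J$, and a \emph{repeat} if this holds
with $j'<j$. Call $J$ \emph{bad} if each $j\in J$ occurs in at least $2h$ shared
pairs. At least half of the shared pairs are repeats, so a bad set of size $t$ has
at least $ht$ repeats.

Choose the $\pi_j(i)$ uniformly and independently, in order of increasing $j$. Given
the earlier choices, a pair is a repeat with probability at most $t/N$. Since $h>e$,
a fixed $t$-set is bad with probability at most
$\binom{kt}{ht}(t/N)^{ht}\le(kt/N)^{ht}$. For $t\le4d$ we have
$(kt/N)^{h-1}\le\Lambda^{1-h}\le8^{-k}$. Hence the expected number of bad sets of
size at most $4d$ is at most
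\[
\sum_{t=1}^{4d}\Big(\frac{em}{t}\Big(\frac{kt}{N}\Big)^{h}\Big)^t
=\sum_{t=1}^{4d}\Big(ek2^k\Big(\frac{kt}{N}\Big)^{h-1}\Big)^t
\le\sum_{t\ge1}(ek4^{-k})^t<1.
\]
Fix a choice without such sets.

Let $0<|\gamma|\le4d$ and $J\coloneqq\{j:\gamma_j\ne0\}$. Pick $j\in J$ that occurs
in fewer than $2h$ shared pairs. If $\gamma_j\notin\mathcal C^\perp$, averaging over
$\mathbf z_j$ shows that $\E\chi_\gamma(\mathbf y)=0$. Otherwise $\gamma_j$ has weight
at least $2h$, so its support contains some $i$ for which $(j,i)$ is not shared. The
variable $\xi_{i,\pi_j(i)}$ then occurs exactly once in the exponent of
$\chi_\gamma(\mathbf y)$, and the mean is again zero.
\end{proof}

Fix such $\pi_1,\dots,\pi_m$. For $u\in\Sigma^{m\times\ell}$ we define a graph $G_u$
on the vertex set $[m]\times[\ell]\times\mathcal C$. The vertex $(j,\sigma,c)$ stands
for the condition
\[
\xi|_j=u_{j\sigma}+c .
\]
Two conditions \emph{clash} if they give different values to a common variable. Two
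distinct vertices are adjacent if their conditions do not clash. Note that the vertex
set does not depend on $u$.

\begin{lem}\label{lem:sound}
For all but a fraction $2^{-35kN}$ of the arrays $u$, we have
$\omega(G_u)\le6N\ell|\mathcal C|$.
\end{lem}

\begin{proof}
The conditions in a clique are satisfied by a common assignment $\xi$. Fix $\xi$. For
each $(j,\sigma)$ it satisfies one vertex $(j,\sigma,c)$ if
$u_{j\sigma}\in\xi|_j+\mathcal C$, and none otherwise. For uniform $u$, the number of
satisfied vertices is therefore binomial with mean
$\mu=m\ell|\mathcal C|2^{-k}=N\ell|\mathcal C|$. It reaches $6\mu$ with probability
at most $(e/6)^{6\mu}\le2^{-6\mu}\le2^{-36kN}$. Now take a union bound over the
$2^{kN}$ assignments.
\end{proof}

\subsection{The Lower Bound}

\begin{thm}[Semidefinite inapproximability of CLIQUE]\label{thm:lower}
There is an absolute constant $C$ such that, for all $4\le\rho\le n$,
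\[
\log\xcp(n,\rho)\ge\left\lfloor\frac n\rho\,2^{-C\sqrt{\log\rho\log\log\rho}}\right\rfloor .
\]
\end{thm}

\begin{proof}
The numbers $\Lambda$, $\ell$ and $k^{2h}$ of Section~\ref{sec:family} depend only on
$k$, and each is $2^{O(\sqrt{k\log k})}$. Let $k\ge4$ be the least integer with
\begin{equation}\label{eq:k}
2^k\ge24\rho\,\ell\,k^{2h}.
\end{equation}
By minimality, $k\le\log\rho+O(\sqrt{k\log k})$. This first gives $k=O(\log\rho)$ and
then $k\le\log\rho+O(\sqrt{\log\rho\log\log\rho})$. The graphs $G_u$ have $d\Delta$
vertices, where $\Delta\coloneqq4k\Lambda2^k\ell|\mathcal C|$. For a large enough
absolute constant $C$,
\begin{equation}\label{eq:Delta}
40k\Delta\le\rho\,2^{C\sqrt{\log\rho\log\log\rho}}.
\end{equation}
If $n<40k\Delta$, the claimed bound is $0$. Otherwise let
$d\coloneqq\lfloor n/\Delta\rfloor\ge40k$, and identify the common vertex set of the
$G_u$ with a subset of $[n]$.

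Consider a $\rho$-approximate semidefinite EF of size $r$, with projection $K$. Let
$\mathcal U$ be the set of arrays $u$ with $\omega(G_u)\le6N\ell|\mathcal C|$. For
$u\in\mathcal U$, \eqref{eq:k} gives $\rho\,\omega(G_u)\le m/2$. So the inequality
$\inp{w^{G_u}}{x}\le m-1$ is valid for $K$.

For $s\in[\ell]^m$ and $z\in\mathcal C^m$, let $b$ be the characteristic vector of the
$m$ vertices $(j,s_j,z_j)$, $j\in[m]$. The point $bb^\T$ lies in $K$. Its slack in
the inequality of $u$ is $F(u_s,z)$, where
\[
F(y,z)\coloneqq-1+\#\{(j,j'):j\ne j',\text{ and }\xi|_j=y_j+z_j
\text{ clashes with }\xi|_{j'}=y_{j'}+z_{j'}\}.
\]

We check the hypotheses of Theorem~\ref{thm:rank}. Split the term of $(j,j')$
according to the values $(c,c')$ of $(z_j,z_{j'})$. Each piece is the product of a
$0/1$-valued function of $(y_j,y_{j'})$ and the indicator of $(z_j,z_{j'})=(c,c')$.
So $F$ has the required form, with
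\[
R=1+m(m-1)|\mathcal C|^2\le16^kN^2\le2^{10k}d^2.
\]
For the pair $(\mathbf y,\mathbf z)$ of Lemma~\ref{lem:uniform}, one assignment
satisfies all the conditions $\xi|_j=\mathbf y_j+\mathbf z_j$. Hence
$F(\mathbf y,\mathbf z)=-1$ always, and (i) holds. Since
$4R^2\le2^{8k+2}N^4\le2^{35kN}$ and slacks are nonnegative, Lemma~\ref{lem:sound}
gives (ii).

By Lemma~\ref{lem:factor}(i) and Theorem~\ref{thm:rank},
$4r^2\ge(r+1)^2\ge2^d/(2R)$. As $d\ge40k\ge160$,
\[
2\log r\ge d-3-10k-2\log d\ge d/2.
\]
Thus $\log r\ge d/4\ge n/(8\Delta)$, and \eqref{eq:Delta} completes the proof.
\end{proof}

Adding isolated vertices to the $G_u$ changes neither their clique numbers nor the
slack matrix. So the theorem holds even if the approximation guarantee is required
only for graphs with $V(G)=[n]$.

\section{A Nearly Matching Semidefinite EF}\label{sec:upper}

In this section we show that a loss of the kind seen in Theorem~\ref{thm:lower} is
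necessary. The relaxation is the Lasserre relaxation of $\COR(n)$ \citep{Lasserre}.
We analyze it separately for large and for small clique numbers.

\subsection{The Relaxation}

From now on, degree means the usual degree of a function of $b\in\{0,1\}^n$. A
function is \emph{$t$-sos} if it is a sum of squares of functions of degree at most
$t$. A monomial of degree $t$ is $t$-sos because it equals its own square. The product
of a $t$-sos and a $t'$-sos function is $(t+t')$-sos.

A \emph{pseudoexpectation of level $t$} is a linear functional $\pE$ on the functions
of degree at most $2t$ that satisfies $\pE1=1$ and is nonnegative on $t$-sos
functions. Let $K_t$ be the set of all matrices $\pE[bb^\T]$ with $\pE$ of level $t$.
It contains $\COR(n)$, and the moment matrix of $\pE$ provides a semidefinite EF of
$K_t$ of size $\sum_{i\le t}\binom ni$.

Fix a graph $G$ with $\emptyset\ne V=V(G)\subseteq[n]$. Write $\omega=\omega(G)$,
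$\bar E=\bar E(G)$ and
\[
S\coloneqq\sum_{i\in V}b_i,\qquad X\coloneqq\sum_{(i,j)\in\bar E}b_ib_j,
\]
so that $\inp{w^G}{bb^\T}=S-X$. The theorem of \citet{MS} states that
\begin{equation}\label{eq:MS}
\sum_{i\in V}z_i^2+\sum_{(i,j)\in\bar E}z_iz_j\ge\frac1\omega\Big(\sum_{i\in V}z_i\Big)^2
\qquad\text{for all }z\in\R_+^V.
\end{equation}

\subsection{Large Clique Numbers}

The next proof rests on the positivity argument of \citet{KM} and \citet{Lovett}. We
measure progress by a potential function that includes the penalty $X$.

\begin{lem}\label{lem:large}
Let $q\ge2$ be an integer, let $0<\theta<1$, and suppose that
$\omega\le\alpha\le\theta^{2q}n/20$. Put $\eta\coloneqq\theta(3/2)^q/(36\alpha)$.
Then every pseudoexpectation of level $t\ge3+(1+1/\eta)\ln(2\theta^{-q})$ satisfies
$\pE[S-X]<\theta n$.
\end{lem}

\begin{proof}
For a pseudoexpectation of level at least $2$, put
\[
p_i\coloneqq\pE b_i\in[0,1],\qquad\Psi\coloneqq\sum_{i\in V}p_i^q,\qquad
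\Phi\coloneqq\Psi-\frac{\theta^q}{2}\pE X.
\]
Since $\pE X\ge0$, we have $\Phi\le\Psi\le n$. Suppose that $\pE[S-X]\ge\theta n$.
Then $\pE X\le n$, and $\Psi\ge\theta^qn$ by convexity. Hence $\Phi\ge\theta^qn/2$.

We claim that from any pseudoexpectation of level at least $3$ with
$\Phi\ge\theta^qn/2$ we can obtain one of the next lower level whose potential is at
least $(1+\eta)\Phi$. Since $\ln(1+\eta)\ge1/(1+1/\eta)$, applying the claim $t-2$
times gives a potential larger than $n$, a contradiction. It remains to prove the
claim.
\medskip

\noindent\textsl{Step 1: Conditioning on one variable.}
Let $\Psi_-\coloneqq\sum_{i\in V}p_i^{q-1}$. Pick $i\in V$ with probability
$p_i^{q-1}/\Psi_-$. Then replace $\pE$ by $f\mapsto\pE[fb_i]/p_i$ with probability
$p_i$, and by $f\mapsto\pE[f(1-b_i)]/(1-p_i)$ with probability $1-p_i$. The result is
a pseudoexpectation of the next lower level, and we mark its parameters by primes.
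This operation preserves $p_j$ and $\pE X$ on average. (When $p_i=1$, this uses
$\pE[f(1-b_i)]=0$ for quadratic $f$, which follows from the Cauchy--Schwarz
inequality.) In particular,
\[
\E\Phi'-\Phi=\E\Psi'-\Psi
=\sum_{j\in V}\E\big[(p_j')^q-p_j^q-qp_j^{q-1}(p_j'-p_j)\big].
\]

Below, indices range over the vertices with $p_i>0$. Let
\[
D_{ij}\coloneqq\frac{\pE[b_ib_j]}{p_ip_j}-1=\frac{\pE[(b_i-p_i)(b_j-p_j)]}{p_ip_j}.
\]
The matrix $D$ is PSD. In the first of the two outcomes, $p_j'=p_j(1+D_{ij})$. Each
bracket above is nonnegative by convexity, so we may discard the second outcome:
\begin{equation}\label{eq:gain}
\E\Phi'-\Phi\ge\frac1{\Psi_-}\sum_{i,j}p_i^qp_j^q\big((1+D_{ij})^q-1-qD_{ij}\big)
=\frac1{\Psi_-}\sum_{l=2}^q\binom ql\sum_{i,j}p_i^qp_j^qD_{ij}^l.
\end{equation}
By the Schur product theorem, the inner sum is nonnegative for every $l$, including
odd $l$.
\medskip

\noindent\textsl{Step 2: Many pairs are negatively correlated.}
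By \eqref{eq:MS}, $\sum_{(i,j)\in\bar E}p_i^qp_j^q\ge\Psi^2/\alpha-\Psi$. A pair with
$D_{ij}>-1/2$ has $p_i^qp_j^q\le p_ip_j\le2\pE[b_ib_j]$. Also
$\pE X\le2\theta^{-q}\Psi$, because $\Phi\ge0$. Therefore
\[
\sum_{i,j:\,D_{ij}\le-1/2}p_i^qp_j^q\ge\frac{\Psi^2}{\alpha}-\Psi-2\pE X
\ge\frac{\Psi^2}{\alpha}-5\theta^{-q}\Psi\ge\frac{\Psi^2}{2\alpha}.
\]
The last step holds because $\Psi/(2\alpha)\ge\theta^qn/(4\alpha)\ge5\theta^{-q}$.
\medskip

\noindent\textsl{Step 3: The gain.}
By Step~2, for even $l$ the inner sum in \eqref{eq:gain} is at least
$2^{-l}\Psi^2/(2\alpha)$. For $q\ge2$,
\[
\sum_{l\ge2\text{ even}}\binom ql2^{-l}=\frac{(3/2)^q+(1/2)^q}{2}-1\ge\frac{(3/2)^q}{9}.
\]
By H\"older's inequality, $\Psi/\Psi_-\ge(\Psi/n)^{1/q}\ge\theta/2$. Altogether
\[
\E\Phi'-\Phi\ge\frac{(3/2)^q}{9}\cdot\frac{\Psi}{2\alpha}\cdot\frac\theta2
=\eta\Psi\ge\eta\Phi .
\]
Some outcome therefore has $\Phi'\ge(1+\eta)\Phi$, as claimed.
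\end{proof}

\subsection{Small Clique Numbers}

If non-edges were forbidden by constraints, $O(\omega)$ levels would give the exact
clique number. Here they are only penalized, so we need another argument. We start
from a P\'olya-type certificate, as in \citet{dKP}, and remove its multiplier with
Chebyshev polynomials.

\begin{lem}\label{lem:small}
If $\rho\ge16$ and $\omega\le n/\rho$, then $\rho\omega-S+X$ is $t$-sos for some
$t=O(\sqrt{\omega n/\rho})$.
\end{lem}

\begin{proof}
Let $Z\coloneqq S+X$, which is $2$-sos. For a tuple
$\mathbf i=(i_1,\dots,i_{2\omega})\in V^{2\omega}$, let $c(\mathbf i)$ count the
ordered pairs of positions $a\ne a'$ with $i_a=i_{a'}$ or $(i_a,i_{a'})\in\bar E$.
Applying \eqref{eq:MS} to the vector of multiplicities of $\mathbf i$ gives
$c(\mathbf i)+2\omega\ge4\omega$. Hence
\[
2\omega(2\omega-1)S^{2\omega-2}Z-2\omega S^{2\omega}
=\sum_{\mathbf i}(c(\mathbf i)-2\omega)\,b_{i_1}\cdots b_{i_{2\omega}}
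\]
is $2\omega$-sos. Adding $2\omega S^{2\omega-2}Z$ and dividing by $4\omega^2$, we see
that
\[
P\coloneqq S^{2\omega-2}\Big(Z-\frac{S^2}{2\omega}\Big)
\]
is $2\omega$-sos.

Let $x_0\coloneqq\rho\omega/2$ and $\nu\coloneqq\lceil\sqrt{n/x_0}\,\rceil$, and let
$T_\nu$ be the Chebyshev polynomial of degree $\nu$. Define
\[
g(x)\coloneqq1-\left(\frac{T_\nu(1+(x_0-x)/n)}{T_\nu(1+x_0/n)}\right)^2,\qquad
\psi(x)\coloneqq\sum_{i=2\omega}^{4\omega}\binom{4\omega}{i}g(x)^i(1-g(x))^{4\omega-i}.
\]
We have $T_\nu(1+x_0/n)\ge1+\nu^2x_0/n\ge2$. So $g(0)=0$, $0\le g\le1$ on $[0,n]$,
and $g\ge3/4$ on $[x_0,n]$. The value $\psi(x)$ is the probability of at most
$2\omega$ failures in $4\omega$ trials with success probability $g(x)$. Thus
$0\le\psi\le1$ on $[0,n]$, and $\psi\ge1/2$ on $[x_0,n]$ by Markov's inequality.
Moreover $\psi$ is divisible by $x^{2\omega}$, and its degree is at most
$8\omega\nu=O(\sqrt{\omega n/\rho})$. Now
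\begin{equation}\label{eq:cert}
\rho\omega-S+X=(1-\psi(S))\,Z+\frac{\psi(S)}{S^{2\omega-2}}\,P
+\Big(\rho\omega-2S+\frac{\psi(S)S^2}{2\omega}\Big).
\end{equation}
The three polynomials $1-\psi(x)$, $\psi(x)/x^{2\omega-2}$ and
$\rho\omega-2x+\psi(x)x^2/(2\omega)$ are nonnegative on $[0,n]$. For the third this is
clear if $x\le x_0$, while for $x\ge x_0$ we have
$\psi(x)x^2/(2\omega)\ge\rho x/8\ge2x$.

By the Markov--Luk\'acs theorem, a polynomial of degree at most $2t$ that is
nonnegative on $[0,n]$ equals $\sigma_0(x)+x(n-x)\sigma_1(x)$, where $\sigma_0$ and
$\sigma_1$ are sums of squares of degree at most $2t$ and $2t-2$. Since $S$ and $n-S$
are $1$-sos, substituting $x=S$ gives a $(t+1)$-sos function. So every term in
\eqref{eq:cert} is $O(\omega\nu)$-sos.
\end{proof}

\subsection{The Upper Bound and the Trade-off}

\begin{thm}[Semidefinite approximation of CLIQUE]\label{thm:upper}
For all $4\le\rho\le n$,
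\[
\log\xcp(n,\rho)=O\Big(\frac n\rho\,2^{-\frac19\sqrt{\log\rho}}+\log^2\rho\Big).
\]
\end{thm}

\begin{proof}
For $\rho<400$, use the exact EF of $\COR(n)$ of size $2^n$. Otherwise let
\[
q\coloneqq\big\lfloor\sqrt{\log\rho}\big\rfloor\ge2,\qquad\theta\coloneqq2^{-q/4},\qquad
\alpha\coloneqq n/\rho,\qquad
t\coloneqq\big\lceil C'(1+\sqrt\theta\,\alpha)\log\rho\big\rceil,
\]
with $C'$ a large absolute constant. We show that $K_t$ is $\rho$-approximate. The
graph without vertices has $w^G=0$, so let $G$ be as above and let $\pE$ have
level~$t$.

If $\omega\ge\alpha$, then $\pE[S-X]\le n\le\rho\omega$.

If $\theta\alpha\le\omega<\alpha$, we apply Lemma~\ref{lem:large}. Its hypothesis on
$\alpha$ holds because $\theta^{2q}=2^{-q^2/2}\ge\rho^{-1/2}\ge20/\rho$. Our $t$ is
large enough because $\ln(2\theta^{-q})\le\log\rho$, and because
$(3/2)^q\ge\theta^{-2}$ gives $1/\eta\le36\theta\alpha$. Hence
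$\pE[S-X]<\theta n\le\rho\omega$.

If $\omega<\theta\alpha$, then $\sqrt{\omega n/\rho}\le\sqrt\theta\,\alpha$, and
Lemma~\ref{lem:small} gives $\pE[S-X]\le\rho\omega$.

It remains to bound the size. It is at most $(en/t)^t$ if $t\le n$, and at most $2^t$
otherwise. As $n/t\le\rho/\sqrt\theta\le\rho^2$, its logarithm is
$O((1+\sqrt\theta\,\alpha)\log^2\rho)$. Finally,
$\sqrt\theta\log^2\rho=2^{-q/8}\log^2\rho=O(2^{-\sqrt{\log\rho}/9})$.
\end{proof}

\begin{cor}\label{cor:tradeoff}
\leavevmode
\begin{enumerate}
\item For every fixed $0<\epsilon<1$, we have
$\xcp(n,n^{1-\epsilon})=2^{n^{\epsilon-o(1)}}$.
\item Every approximate semidefinite EF of CLIQUE of size at most
$2^{2^{\sqrt{\log n}}}$ has approximation factor at least
$n/2^{O(\sqrt{\log n\log\log n})}$.
\item The factor $n/2^{\sqrt{\log n}/10}$ is achieved by a semidefinite EF of size
$n^{O(\log n)}$.
\end{enumerate}
\end{cor}

\begin{proof}
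Apply Theorems~\ref{thm:lower} and~\ref{thm:upper}, for large $n$, with
$\rho=n^{1-\epsilon}$, with $\rho=n/2^{(C+2)\sqrt{\log n\log\log n}}$, and with
$\rho=n/2^{\sqrt{\log n}/10}$, respectively.
\end{proof}

For the factor in (iii), LPs need size $2^{\Omega(2^{\sqrt{\log n}/10})}$ by
\citet{BM}. So SDPs are superpolynomially smaller than LPs for approximating CLIQUE
itself, although by (i) they do not improve the power of $n$ in the exponent.

\section{Concluding Remarks}

We have shown that LPs and SDPs obey the same trade-off for CLIQUE to first order, and
that the saving of SDPs in the exponent is $2^{(\log\rho)^{1/2+o(1)}}$, up to the
additive term in \eqref{eq:main}. We have not determined this saving exactly. Its
logarithm lies between $\Omega(\sqrt{\log\rho})$ and
$O(\sqrt{\log\rho\log\log\rho})$. The factor $\log\log\rho$ enters through the size of
the code $\mathcal C$. Removing it would also improve the gap of \citet{Tulsiani} for
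the Lasserre hierarchy.

Like the theorem of \citet{BFPS}, our lower bound concerns feasible regions that do
not depend on the graph. One could also allow $K$ to be intersected with the equations
$x_{ij}=0$ for the non-edges of $G$. This amounts to unbounded penalties, whereas
Theorem~\ref{thm:rank} uses a bound on the entries of the slack matrix. We leave open
whether Theorem~\ref{thm:lower} holds in that stronger model.

\end{document}
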